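\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[Exact multiplicity for Paneitz type equations]{Exact multiplicity for Paneitz type equations and constant $Q$-curvature metrics of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\prod_{j=1}^k(1-\mu_j^{-2}\partial_t^2)v=v^p$, with $p>1$ and distinct $\mu_j>0$. For $k=2$ it is the one-dimensional Paneitz type equation. We prove that its nonconstant positive solutions either decay at infinity or are periodic. The periodic ones form a single curve of nondegenerate solutions, along which the period is strictly monotone. As applications, for all $n>2k$, we classify the positive solutions of $(-\Delta)^ku=u^{(n+2k)/(n-2k)}$ on $\re^n\setminus\{0\}$ which are singular at the origin, and we determine all metrics of constant $Q$-curvature of order $2k$ conformal to a product $\Sp^1\times\Sp^{n-1}$. If the circle has length $T$, there are exactly $\lceil T/T_0\rceil$ of them up to scaling and rotation, for an explicit constant $T_0$.
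\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $k\geq1$ and real numbers $p>1$ and $0<\mu_1<\dots<\mu_k$. The subject of this article is the set of positive solutions on $\re$ of
\begin{equation}\label{ODE}
Pv:=\prod_{j=1}^k\Big(1-\frac1{\mu_j^2}\frac{d^2}{dt^2}\Big)v=v^p .
\end{equation}
For $k=2$ this is the \emph{Paneitz type equation} $v''''-\alpha v''+\beta(v-v^p)=0$, with arbitrary $\alpha,\beta>0$ such that $\alpha^2>4\beta$.

The equation comes from conformal geometry. On a Riemannian manifold $(M^n,g)$ with $n>2k$, C. R. Graham, R. Jenne, L. Mason and G. Sparling \cite{GJMS} constructed a self-adjoint operator $P_g$ with leading term $(-\Delta_g)^k$. It is the conformal Laplacian if $k=1$ and the Paneitz operator if $k=2$. In the geometric statements we always take
\begin{equation}\label{geom}
\gamma=\frac{n-2k}2,\qquad p=\frac{n+2k}{n-2k},\qquad \mu_j=\gamma+2(j-1),\qquad \kappa=\mu_1^2\cdots\mu_k^2 .
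\end{equation}
If $\tilde g=v^{2/\gamma}g$ then $P_{\tilde g}\psi=v^{-p}P_g(v\psi)$. The $Q$-curvature of order $2k$ is $Q_g=\gamma^{-1}P_g1$. Hence $\tilde g$ has constant $Q$-curvature exactly when $P_gv$ is a constant multiple of $v^p$.

One would like to know how many such metrics there are in a given conformal class. In the class of a closed positive Einstein metric they are all Einstein. This was proved by J. V\'etois \cite{Vetois} for $k=2$, and recently by D. Lin and W. Wu \cite{LW} for $k=3$. Riemannian products behave differently. For $k=2$, R. Bettiol, P. Piccione and Y. Sire \cite{BPS} found additional solutions by local bifurcation and covering arguments, and S. Alarc\'on, J. Petean and C. Rey \cite{APR} by variational methods. J. Julio-Batalla and J. Petean \cite{JP} reduced the problem, on products where one factor has a suitable isoparametric function, to a Paneitz type ordinary differential equation. They showed that critical points of its solutions are nondegenerate, and deduced by global bifurcation that the number of solutions tends to infinity as the other factor shrinks. All these multiplicity results are lower bounds. They leave open whether the branches fold or bifurcate again, and whether there are solutions off the branches.

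For $k=1$ the model of a complete answer is the product $\Sp^1\times\Sp^{n-1}$, studied by O. Kobayashi \cite{Ko} and R. Schoen \cite{Schoen}. That answer rests on the classification of singular solutions on $\re^n\setminus\{0\}$ \cite{CGS}, and on the monotonicity of the period of a second order oscillator (see for instance \cite{BDL}). In higher order, periodic solutions were constructed by Z. Guo, X. Huang, L. Wang and J. Wei \cite{GHWW} for $k=2$, and by T. Jin and J. Xiong \cite{JX} in general. The classification was obtained for $k=2$ by R. Frank and T. K\"onig \cite{FK}, building on work of J. B. van den Berg \cite{vdB}. The case $k=3$ is treated by J. H. Andrade and J. Wei \cite{AW}. As far as we know, the classification was open for $k\geq4$, and the monotonicity of the period, hence the number of solutions, was open for every $k\geq2$.

We will prove both in every order. Let $\widehat P(\xi)=\prod_j(1+\xi^2/\mu_j^2)$, and define $T_0>0$ by
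$$\widehat P(2\pi/T_0)=p .$$

\begin{theorem}\label{Main}
For every $T>T_0$, Equation \eqref{ODE} has exactly one positive solution $v_T$ with minimal period $T$ and a maximum at $0$. It is even, and $v_T'<0$ on $(0,T/2)$. Moreover:
\begin{enumerate}
\item Up to translation, every positive solution on $\re$ is the constant $1$, one of the $v_T$, or an even solution which decreases to $0$ on $(0,\infty)$.
\item $v_T$ depends smoothly on $T$, and $T\mapsto\min v_T$ is a decreasing homeomorphism from $(T_0,\infty)$ onto $(0,1)$.
\item The only bounded solutions of $P\phi=pv_T^{p-1}\phi$ are the multiples of $v_T'$.
\end{enumerate}
\end{theorem}

With the parameters \eqref{geom} this has the following two consequences.

\begin{theorem}\label{Singular}
Let $n>2k$, and let $u$ be a smooth positive solution of $(-\Delta)^ku=\kappa u^p$ on $\re^n\setminus\{0\}$ which is unbounded near the origin. Then either $u=|x|^{-\gamma}$, or
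$$u(x)=|x|^{-\gamma}\,v_T(\log|x|+\tau)$$
for a unique $T>T_0$ and some $\tau\in\re$.
\end{theorem}

\begin{theorem}\label{Count}
Let $n>2k$, and let $g_T$ be the product metric on $(\re/T\mathbb Z)\times\Sp^{n-1}$. Up to constant factors and rotations of the circle, the conformal class of $g_T$ contains exactly $\lceil T/T_0\rceil$ metrics of constant $Q$-curvature of order $2k$. They are $g_T$ and
$$v_{T/j}^{2/\gamma}\,g_T,\qquad j\in\mathbb Z,\quad 1\leq j<T/T_0 .$$
At $v=v_{T/j}$ the linearized operator $P_{g_T}-\kappa pv^{p-1}$ has kernel $\re v'$ and exactly $2j-1$ negative eigenvalues.
\end{theorem}

No symmetry is assumed in these two theorems. The bifurcation diagram is thus completely determined. Up to rotation, one branch leaves the product metric at each $T=jT_0$. It is a graph over $(jT_0,\infty)$, it has no secondary bifurcations, and there are no other solutions. For example, take the fourth order $Q$-curvature in dimension $6$. Then $(\mu_1,\mu_2)=(1,3)$, $p=5$ and $T_0=2\pi(\sqrt{61}-5)^{-1/2}\approx3.75$. So the product metric is the only solution when $T\leq T_0$, and there are exactly three when $T=10$.

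Let us describe the proofs. The reduction to \eqref{ODE} follows known lines and is given in Section 2. In Section 3 we show that a positive solution of \eqref{ODE} is determined by the two numbers $v(0)$ and $v'(0)$, although the equation has order $2k$. For $k=2$ this is due to van den Berg, whose proof uses an invariant orthant. For general $k$ we use an invariant orthant in the exterior power $\Lambda^{k-1}\re^{2k}$, together with the symplectic structure of the equation. The use of sign changes and exterior powers for cyclic systems goes back to the theory of total positivity \cite{Karlin,Schwarz} and to J. Mallet-Paret and H. Smith \cite{MPS}.

The main new idea is in Section 4. Over half a period, $v''$ is a function $F$ of $v$. We consider the property that \emph{$F$ is concave where it is decreasing}. It turns out to be preserved by each of the operations $v\mapsto v^p$ and $v\mapsto P^{-1}v$. For a solution it implies an inequality $v''\leq\lambda(1-v)$, and this inequality implies nondegeneracy. The last implication plays a kernel element with one sign change against explicit elements of the range. This is a familiar scheme, used for instance by R. Frank and E. Lenzmann \cite{FL}, who also pass from nondegeneracy to uniqueness by continuation. In Section 5 we show that the property propagates along the whole branch, and we prove the three theorems. One elementary computation is left to the Appendix.

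We do not treat fractional orders, nor products in which $\Sp^{n-1}$ is replaced by another Einstein manifold.

\section{The GJMS equation on the cylinder}

In this section the parameters are those in \eqref{geom}. Put $t=\log|x|$ and $\theta=x/|x|$. Then $g=|x|^{-2}dx^2$ is the product metric on $\re\times\Sp^{n-1}$, and conformal covariance gives
$$P_gv=|x|^{\gamma p}(-\Delta)^k(|x|^{-\gamma}v).$$
If $Y$ is a spherical harmonic of degree $\ell$ then $-\Delta(|x|^aY)=(\ell-a)(\ell+a+n-2)|x|^{a-2}Y$. Applying this $k$ times we get
\begin{equation}\label{modes}
P_g\big(w(t)Y\big)=\kappa\,(P_\ell w)\,Y,\qquad P_\ell=\kappa^{-1}\prod_{j=1}^k\Big(-\frac{d^2}{dt^2}+(\mu_j+\ell)^2\Big).
\end{equation}
In particular $P_0=P$. The function $u=|x|^{-\gamma}v$ solves $(-\Delta)^ku=\kappa u^p$ if and only if $P_gv=\kappa v^p$. When $v=v(t)$, this is Equation \eqref{ODE}.

\begin{lemma}\label{Integral}
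Every smooth positive solution of $(-\Delta)^ku=\kappa u^p$ on $\re^n\setminus\{0\}$ satisfies
\begin{equation}\label{IE}
u(x)=c\kappa\int_{\re^n}|x-y|^{2k-n}u(y)^p\,dy,
\end{equation}
where $c|x|^{2k-n}$ is the fundamental solution of $(-\Delta)^k$.
\end{lemma}

\begin{proof}
We use the test function method of \cite{MP}. Let $\chi(t)$ be a sufficiently high power of a cutoff function equal to $1$ on $[0,1]$. Then $|P\chi|\leq C\chi^{1/p}$, and so
$$\int v^p\chi=\int v\,P\chi\leq C\Big(\int v^p\chi\Big)^{1/p}.$$
Translating $\chi$, we see that the integrals of $v^p$, and hence of $v$, over the slabs $[a,a+1]\times\Sp^{n-1}$ are uniformly bounded.

The right side of \eqref{IE} equals $|x|^{-\gamma}\tilde v$, where
$$\tilde v(t,\theta)=c\kappa\int\big(2\cosh(t-t')-2\theta\cdot\theta'\big)^{-\gamma}v(t',\theta')^p\,dt'd\theta' .$$
The kernel is locally integrable and decays exponentially. So $\tilde v$ also has uniformly bounded integrals over slabs, and $P_g(v-\tilde v)=0$. Each spherical harmonic coefficient of $v-\tilde v$ is then a tempered solution of $P_\ell w=0$. It vanishes, because the characteristic roots of $P_\ell$ are real and nonzero.
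\end{proof}

The next result is due to W. Chen, C. Li and B. Ou \cite{CLO}; see also \cite{Lin,WX}. We recall its proof.

\begin{proposition}\label{Radial}
A positive solution of \eqref{IE} which is smooth on $\re^n\setminus\{0\}$ and unbounded near the origin is radial.
\end{proposition}

\begin{proof}
Let $H$ be a hyperplane through $0$, and let $z\in H\setminus\{0\}$. The Kelvin transform $\bar u$ of $u$ with center $z$ solves \eqref{IE} and is $O(|x|^{2k-n})$ at infinity. It is smooth except at $z$ and at the image $z^*$ of the origin. Both points lie in $H$, and $\bar u$ is unbounded near $z^*$.

Let $\Sigma$ be a closed half-space disjoint from $H$, and let $\bar u_\Sigma$ be the reflection of $\bar u$ in $\partial\Sigma$. On $\Sigma$, the difference $\bar u-\bar u_\Sigma$ is the integral over $\Sigma$ of $\bar u^p-\bar u_\Sigma^p$ against a positive kernel bounded by $C|x-y|^{2k-n}$. By the Hardy--Littlewood--Sobolev inequality, $w=(\bar u-\bar u_\Sigma)^+$ satisfies
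$$\|w\|_{L^{p+1}(\Sigma)}\leq C\|\bar u\|^{p-1}_{L^{p+1}(\Sigma\cap\{w>0\})}\|w\|_{L^{p+1}(\Sigma)} .$$
Thus $w=0$ when $\Sigma$ is far from $H$. Suppose that $w=0$ for some $\Sigma$. Then $\bar u\not\equiv\bar u_\Sigma$, because of the singularity at $z^*$, so $\bar u<\bar u_\Sigma$ in the interior of $\Sigma$. For nearby half-spaces the norm of $\bar u$ on $\{w>0\}$ is therefore small, and again $w=0$.

So $\partial\Sigma$ can be moved up to $H$ from both sides. Hence $\bar u$ is symmetric with respect to $H$, and so is $u$.
\end{proof}

\section{Results on the ordinary differential equation}

In this section and the next, $p>1$ and $0<\mu_1<\dots<\mu_k$ are arbitrary. Let $R_j$ be convolution with $\frac{\mu_j}2e^{-\mu_j|t|}$, which inverts $1-\mu_j^{-2}d^2/dt^2$, and let $K=R_1\cdots R_k$. The kernel of $K$ is positive. By partial fractions, this kernel and its derivatives of order less than $2k$ are bounded by $Ce^{-\mu_1|t|}$.

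\begin{lemma}\label{Bounds}
Every nonnegative solution of \eqref{ODE} on $\re$ satisfies $v=Kv^p$, and so it is positive or identically zero. The functions $v,v',\dots,v^{(2k)}$ are bounded by a constant which is independent of the solution. A nonconstant solution takes values both above and below $1$.
\end{lemma}

\begin{proof}
As in Lemma \ref{Integral}, the integrals of $v^p$ over unit intervals are bounded by a constant independent of $v$. Then $v-Kv^p$ is a tempered solution of $Pw=0$, so it vanishes. The bounds follow.

Let $\chi\geq0$ be a cutoff function equal to $1$ near $0$, and let $\chi_r(t)=\chi(t/r)$. Then
$$\int(v^p-v)\chi_r=\int v\,(P-1)\chi_r=O(1/r)\qquad\text{as }r\to\infty .$$
So if $v^p-v$ does not change sign it vanishes identically, and $v$ is constant.
\end{proof}

Consequently any sequence of positive solutions has a subsequence converging in $C^{2k}_{loc}$ to a solution. If the limit is positive, the convergence is smooth.

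\begin{proposition}\label{Simple}
Let $V\geq0$ be bounded and continuous, and let $w$ be a solution of $Pw=Vw$ on $\re$ with at most polynomial growth. If $w(t_0)=w'(t_0)=0$ for some $t_0$, then $w\equiv0$.
\end{proposition}

\begin{proof}
This is clear for $k=1$. Assume that $k\geq2$, $t_0=0$ and $w\not\equiv0$. Since $w=K(Vw)$, the derivatives of $w$ of order less than $2k$ have at most polynomial growth. We will show that they cannot.

For small $\delta>0$ the polynomial $\prod_j(1-z^2/\mu_j^2)+\delta$ has $2k$ real roots $d_1,\dots,d_{2k}$. Put $x_1=w$ and $x_{i+1}=x_i'-d_ix_i$. The equation becomes the system
\begin{equation}\label{system}
x_i'=d_ix_i+x_{i+1}\quad(i<2k),\qquad x_{2k}'=d_{2k}x_{2k}+(-1)^kUx_1,
\end{equation}
where $U=\mu_1^2\cdots\mu_k^2\,(V+\delta)$ lies between two positive constants.

\smallskip
\emph{Step 1: sign changes.} For $x\in\re^{2k}$ let $S(x)$ be the number of sign changes among its nonzero coordinates, and let $\bar x_i=(-1)^ix_i$. Two consecutive nonzero coordinates, with indices $i<i'$, contribute at most $i'-i$ to $S(x)+S(\bar x)$. Since $x_1(0)=x_2(0)=0$, we get $S(x(0))+S(\bar x(0))\leq2k-3$.

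The curve $\bar x(-t)$ solves \eqref{system} with $d_i$ and $U(t)$ replaced by $-d_i$ and $U(-t)$. This is the system associated with $-w(-t)$ and another ordering of the roots. So we may assume that $S(x(0))\leq k-2$.

Split $\{1,\dots,2k\}$ into $k-1$ nonempty consecutive blocks on each of which $x(0)$ does not change sign. Then $x(0)$ is a linear combination of nonzero vectors $y_1,\dots,y_{k-1}$ with nonnegative coordinates, where $y_i$ is supported in the $i$-th block. Hence $\xi=y_1\wedge\dots\wedge y_{k-1}$ is nonzero and has nonnegative coordinates in the standard basis $e_I$ of $\Lambda^{k-1}\re^{2k}$. Also $\xi=x(0)\wedge\eta$ for some $\eta\in\Lambda^{k-2}\re^{2k}$.

\smallskip
\emph{Step 2: positivity.} Let $\Phi(t)$ be the fundamental matrix of \eqref{system}, with singular values $\sigma_1\geq\dots\geq\sigma_{2k}$. The matrix $A=\Lambda^{k-1}\Phi$ solves $A'=B(t)A$, where $B$ is the derivation induced by the coefficient matrix of \eqref{system}.

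The off-diagonal entries of $B$ are of two kinds. Replacing an index $i+1\in I$ by $i\notin I$ gives the entry $1$. Replacing $1\in I$ by $2k\notin I$ gives the entry $(-1)^{k-2}(-1)^kU=U$. These moves shift one element of $I\subset\mathbb Z/2k\mathbb Z$ to the preceding place, if that place is vacant, and they lead from any $I$ to any other. By comparison with constant matrices, all entries of the transition matrices of $A'=BA$ over unit time intervals lie between two fixed positive constants.

Let $t=m\geq2$ be an integer. Then $A$ is a product of $m$ such matrices, so all its entries are comparable, uniformly in $m$. By Birkhoff's contraction theorem \cite{Birkhoff}, there is $\vartheta<1$ such that
$$\frac{A_{IJ}A_{I'J'}}{A_{IJ'}A_{I'J}}=1+O(\vartheta^m)$$
for all indices. Thus the $2\times2$ minors of $A$ are $O(\vartheta^m\|A\|^2)$. The two largest singular values of $A$ are $\sigma_1\cdots\sigma_{k-1}$ and $\sigma_1\cdots\sigma_{k-2}\sigma_k$. It follows that
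\begin{equation}\label{gap}
\sigma_k\leq C\vartheta^m\sigma_{k-1}.
\end{equation}
Since $\xi$ has nonnegative coordinates, we also have
$$c\,\sigma_1\cdots\sigma_{k-1}\leq|A\xi|=|x(m)\wedge(\Lambda^{k-2}\Phi)\eta|\leq C|x(m)|\,\sigma_1\cdots\sigma_{k-2}.$$
Therefore $|x(m)|\geq c\,\sigma_{k-1}$.

\smallskip
\emph{Step 3: the symplectic structure.} We have $w_1Pw_2-w_2Pw_1=\frac d{dt}[w_1,w_2]$, where $[\cdot,\cdot]$ is a nondegenerate bilinear form, with constant coefficients, in the derivatives of order less than $2k$. This form is constant on pairs of solutions. So $\Phi^{\top}J\Phi=J$ for a fixed invertible matrix $J$, that is, $\Phi^{-1}=J^{-1}\Phi^\top J$. Comparing the $k$-th singular values of both sides gives $1/\sigma_{k+1}\leq C\sigma_k$. As $\sigma_k\geq\sigma_{k+1}$, we get $\sigma_k\geq c>0$.

With \eqref{gap} this yields $|x(m)|\geq c\,\vartheta^{-m}$, a contradiction.
\end{proof}

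\begin{theorem}\label{Plane}
Two positive solutions of \eqref{ODE} on $\re$ with the same value and the same derivative at one point are equal. A nonconstant positive solution $v$ has only nondegenerate critical points. After a translation it is even, and one of the following holds:
\begin{enumerate}
\item there is $L>0$ such that $v$ has minimal period $2L$ and $v'<0$ on $(0,L)$;
\item $v'<0$ on $(0,\infty)$ and $v\to0$ at infinity.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{Bounds}, Proposition \ref{Simple} applies to the difference of two solutions, and also to $v'$. This proves the first two assertions. Comparing $v$ with its reflection, we see that $v$ is symmetric about each of its critical points. If there are at least two, we take two consecutive ones and obtain (1).

Otherwise $v$ has limits at $\pm\infty$. These are constant solutions, so they equal $0$ or $1$. Since $v$ takes values above and below $1$, it is not monotone. Hence it has exactly one critical point and the two limits agree. For the same reason they cannot equal $1$, and we obtain (2).
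\end{proof}

\section{Nondegeneracy of periodic solutions}

Let $L>0$. We call a smooth, positive, even, $2L$-periodic function $u$ a \emph{wave} if $u'<0$ on $(0,L)$ and $u''(0)<0<u''(L)$. By Theorem \ref{Plane}, every nonconstant positive periodic solution is a translate of a wave. Given a wave with range $[a,b]$, define the functions $F=F_u$ and $\Pi$ on $[a,b]$ by
$$u''=F(u),\qquad (u')^2=\Pi(u),\qquad\text{so that}\qquad \Pi(s)=2\int_a^sF .$$
We have
$$F'(u)=\frac{u'''}{u'},\qquad F''(u)=\frac1{u'}\Big(\frac{u'''}{u'}\Big)'.$$
Since $u$ is even about $0$ and $L$, and the zeros of $u'$ are simple, both expressions extend smoothly to $t\in[0,L]$. They depend continuously on $u$ in the $C^\infty$ topology. In particular $F\in C^2[a,b]$.

\begin{definition}
A wave $u$ belongs to the class $\CC$ if $\min(F_u',0)$ is nonincreasing on $[a,b]$.
\end{definition}

The class $\CC$ is invariant under multiplication by positive constants and under rescaling of $t$. It is closed under smooth limits, provided that the limit is a wave.

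Let $u\in\CC$. Since $F(a)>0>F(b)$, the set $\{F'<0\}$ is an interval with endpoints $s_*$ and $b$, for some $s_*\in[a,b)$. Then
\begin{equation}\label{shape}
\begin{gathered}
F\text{ is positive and nondecreasing on }[a,s_*],\\
F\text{ is concave and strictly decreasing on }[s_*,b].
\end{gathered}
\end{equation}
So $F$ has exactly one zero, and it lies in $(s_*,b)$. Equivalently, there is $\tau(u)\in(0,L)$ such that $u''<0$ on $[0,\tau(u))$ and $u''>0$ on $(\tau(u),L]$. From $u''''=F''\Pi+F'F$ we get
\begin{equation}\label{fourth}
u''''(\tau(u))\leq0 .
\end{equation}

\begin{lemma}\label{Resolvent}
If $u\in\CC$ then $R_ju\in\CC$.
\end{lemma}

\begin{proof}
Let $\tilde u=R_ju$, $y=-u'$ and $\tilde y=-\tilde u'$. Then $\tilde y-\mu_j^{-2}\tilde y''=y>0$ on $(0,L)$, and $\tilde y(0)=\tilde y(L)=0$. By the maximum principle and Hopf's lemma, $\tilde u$ is a wave.

For $\lambda>0$ put $h_\lambda=y''+\lambda y=(F_u'(u)+\lambda)\,y$. Since $u$ decreases on $(0,L)$, the condition $u\in\CC$ says that there are no $\lambda>0$ and $0<t_1<t_2<L$ with $h_\lambda(t_1)>0>h_\lambda(t_2)$. The corresponding function $\tilde h_\lambda$ for $\tilde u$ vanishes at $0$ and $L$, and $\tilde h_\lambda-\mu_j^{-2}\tilde h_\lambda''=h_\lambda$.

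Suppose that $\tilde h_\lambda(t_1)>0>\tilde h_\lambda(t_2)$ with $t_1<t_2$. Let $t_1'$ be a maximum point of $\tilde h_\lambda$ on $[0,t_2]$, and let $t_2'$ be a minimum point on $[t_1',L]$. Both are interior points, so $h_\lambda(t_1')>0>h_\lambda(t_2')$. This is a contradiction.
\end{proof}

\begin{lemma}\label{Power}
If $u\in\CC$ then $f=u^p$ is a wave, and
\begin{equation}\label{strict}
F_f''<0\quad\text{at every point where}\quad F_f'\leq0 .
\end{equation}
\end{lemma}

The proof is in the Appendix. A wave which satisfies \eqref{strict} clearly belongs to $\CC$. By compactness, \eqref{strict} is an \emph{open} condition on waves in the $C^\infty$ topology.

\begin{proposition}\label{Inequality}
If $v\in\CC$ solves \eqref{ODE}, then there is $\lambda>0$ such that $v''\leq\lambda(1-v)$.
\end{proposition}

\begin{proof}
Let $u_k=v^p$ and $u_{j-1}=R_ju_j$, so that $u_0=v$ and
$$u_j=u_{j-1}-\mu_j^{-2}u_{j-1}'' .$$
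By Lemmas \ref{Resolvent} and \ref{Power}, all the $u_j$ belong to $\CC$. Let $\tau_j=\tau(u_j)$. Differentiating twice and using \eqref{fourth},
$$u_j''(\tau_{j-1})=-\mu_j^{-2}u_{j-1}''''(\tau_{j-1})\geq0 ,$$
so $\tau_j\leq\tau_{j-1}$. It follows that $u_j''(\tau_0)\geq0$ for every $j$. Hence at $\tau_0$ we have
$$v^p-v=-\sum_{j=1}^k\mu_j^{-2}u_{j-1}''\leq0,$$
that is, $v(\tau_0)\leq1$.

Let $F=F_v$. By Lemma \ref{Bounds}, $1\in(a,b)$. We have just seen that the zero of $F$ is at most $1$. So $s_*<1$, $F(1)\leq0$ and $\lambda:=-F'(1)>0$. On $[s_*,b]$, concavity gives $F(s)\leq\lambda(1-s)$. On $[a,s_*]$, we have $F(s)\leq F(s_*)\leq\lambda(1-s_*)\leq\lambda(1-s)$.
\end{proof}

\begin{theorem}\label{Nondegenerate}
If $v\in\CC$ solves \eqref{ODE} and has period $2L$, then $\LL=P-pv^{p-1}$ is injective on even $2L$-periodic functions.
\end{theorem}

\begin{proof}
From the equation and its second derivative,
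$$\LL v=(1-p)v^p,\qquad \LL1=1-pv^{p-1},\qquad \LL v''=p(p-1)v^{p-2}(v')^2 .$$
Take $\lambda$ from Proposition \ref{Inequality}. Then $\LL(v''+2\lambda)=v^pG(v)$, where
$$G(s)=p(p-1)\frac{\Pi(s)}{s^2}+2\lambda\Big(\frac1{s^{p}}-\frac ps\Big).$$
By convexity, $1-s^{1-p}\leq(p-1)(s-1)$. So on $(a,b)$,
$$G'(s)=\frac{2p}{s^2}\Big[(p-1)\Big(F-\frac\Pi s\Big)+\lambda(1-s^{1-p})\Big]
\leq\frac{2p(p-1)}{s^2}\Big[F+\lambda(s-1)-\frac\Pi s\Big]<0 .$$

Suppose that $\phi\not\equiv0$ is even, $2L$-periodic and satisfies $\LL\phi=0$. Since $\LL$ is self-adjoint,
\begin{equation}\label{orth}
\int_0^L\phi\,v^p=\int_0^L\phi\,v^pG(v)=0 .
\end{equation}
The functions $\phi$ and $v'$ are linearly independent bounded solutions of $Pw=pv^{p-1}w$. By Proposition \ref{Simple}, no nontrivial linear combination of them has a double zero. So their Wronskian never vanishes, and $\phi/v'$ is strictly monotone on $(0,L)$.

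By the first equality in \eqref{orth}, $\phi$ therefore changes sign at exactly one point $t_1\in(0,L)$. The function $G(v)-G(v(t_1))$ also changes sign exactly at $t_1$. Its product with $\phi v^p$ then has nonzero integral, which contradicts \eqref{orth}.
\end{proof}

\section{Bifurcation}

We first find one solution in $\CC$, and then we continue it. In this section a wave of period $T$ means a wave with $2L=T$. Functions with different periods are compared after rescaling $t$.

\begin{lemma}\label{Limit}
Let $v$ be a nonconstant positive periodic solution of \eqref{ODE} which is, up to a constant factor, a smooth limit of elements of $\CC$. Then $v\in\CC$.
\end{lemma}

\begin{proof}
We have $v'\leq0$ on $[0,L]$, and the zeros of $v'$ are simple by Theorem \ref{Plane}. So $v$ is a wave, and hence it belongs to $\CC$.
\end{proof}

\begin{lemma}\label{Start}
For every $T>T_0$, Equation \eqref{ODE} has a solution in $\CC$ with period $T$.
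\end{lemma}

\begin{proof}
We work on $\re/T\mathbb Z$ with the invariant probability measure. There $K$ is positive definite, and its kernel lies between two positive constants. Let
$$I(f)=\|f\|_{(p+1)/p}^{-2}\int fKf .$$
The constant $1$ is a critical point of $I$, and
$$I\big(1+\varepsilon\cos(2\pi t/T)\big)=1+\frac{\varepsilon^2}2\Big(\frac1{\widehat P(2\pi/T)}-\frac1p\Big)+O(\varepsilon^3).$$
The coefficient of $\varepsilon^2$ is positive because $T>T_0$. Let $u_0$ be the positive multiple of $1+\varepsilon\cos(2\pi t/T)$ with $\|u_0\|_{p+1}=1$. For small $\varepsilon>0$ we have $I(u_0^p)>1$. Also $u_0\in\CC$, since $F_{u_0}$ is affine.

Define $m_i=\|Ku_i^p\|_{p+1}$ and $u_{i+1}=Ku_i^p/m_i$. By Lemmas \ref{Resolvent} and \ref{Power}, every $u_i$ belongs to $\CC$. Let $I_i=I(u_i^p)=\int u_i^pKu_i^p$. The inequalities of H\"older and Cauchy--Schwarz give
$$I_i\leq m_i=\int u_{i+1}^pKu_i^p\leq\sqrt{I_iI_{i+1}} .$$
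So $I_i\leq m_i\leq I_{i+1}$. Both sequences are bounded, so they converge to the same number $m>1$.

The bounds on the kernel show that the $u_i$ are uniformly bounded above and away from zero. Each step of the iteration gains derivatives, so the $u_i$ are bounded in every $C^r$. A subsequence converges smoothly to a function $u>0$ with $\|u\|_{p+1}=1$ and
$$\int u^pKu^p=\|Ku^p\|_{p+1}=m .$$
By the equality case of H\"older's inequality, $Ku^p=mu$. Since $m>1$, $u$ is not constant. Hence $m^{-1/(p-1)}u$ solves \eqref{ODE}, and it belongs to $\CC$ by Lemma \ref{Limit}.
\end{proof}

\begin{proposition}\label{Branch}
There is a smooth family of solutions $v_T\in\CC$ of \eqref{ODE}, for $T\in(T_0,\infty)$, where $v_T$ has period $T$. Moreover $v_T\to1$ as $T\to T_0$.
\end{proposition}

\begin{proof}
Let $v\in\CC$ be a solution with period $T_1$. Rescale the period to $2\pi$ and work in the space of even periodic $C^{2k}$ functions. The linearized operator is Fredholm of index zero, and it is injective by Theorem \ref{Nondegenerate}. By the implicit function theorem, the solutions near $v$ with period near $T_1$ form a smooth curve $T\mapsto v_T$. By the equation, this curve is continuous in $C^\infty$.

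The wave $v^p$ satisfies the open condition \eqref{strict}. Hence $v_T^p\in\CC$ for $T$ near $T_1$, and $v_T=Kv_T^p\in\CC$ by Lemma \ref{Resolvent}. So solutions in $\CC$ can always be continued locally within $\CC$.

Start from a solution given by Lemma \ref{Start}, and let $(T_-,T_+)$ be the maximal interval on which it can be continued within $\CC$. Multiply the identity $Pv_T'=pv_T^{p-1}v_T'$ by $\sin(2\pi t/T)$ and integrate over a period. Since $v_T'\sin(2\pi t/T)\leq0$, we obtain
\begin{equation}\label{freq}
p\min v_T^{p-1}\leq\widehat P(2\pi/T)\leq p\max v_T^{p-1}.
\end{equation}
By Lemma \ref{Bounds} the right side is bounded, so $T_->0$.

Let $T^*$ be a finite endpoint of the interval, and let $v^*$ be a subsequential limit of $v_T$ as $T\to T^*$. Since $\max v_T>1$, the solution $v^*$ is positive. If it were nonconstant, it would belong to $\CC$ by Lemma \ref{Limit}. The local curve through $v^*$ would then extend our family beyond $T^*$, contradicting maximality. So $v^*\equiv1$, and \eqref{freq} gives $T^*=T_0$. We conclude that $T_-=T_0$ and $T_+=\infty$, and that $v_T\to1$ as $T\to T_0$.
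\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $a(T)=\min v_T\in(0,1)$. By Theorem \ref{Plane}, two positive periodic solutions with the same minimum are translates of each other. Since $v_T$ has minimal period $T$, the continuous function $a$ is injective. As $a(T)\to1$ when $T\to T_0$, it is strictly decreasing.

Suppose that $a(T)\to a_\infty>0$ as $T\to\infty$. Then the solutions $v_T(\,\cdot\,+T/2)$ subconverge to a solution which equals $a_\infty\in(0,1)$ at $0$ and is nondecreasing on $[0,\infty)$. This solution is nonconstant, it is not periodic, and it does not tend to $0$. This contradicts Theorem \ref{Plane}. Therefore $a$ maps $(T_0,\infty)$ onto $(0,1)$, which proves (2).

Any nonconstant positive periodic solution has its minimum in $(0,1)$, by Lemma \ref{Bounds}. It is therefore a translate of some $v_T$. This proves the uniqueness statement and, together with Theorem \ref{Plane}, it proves (1).

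Finally, write $v_T(t)=\hat v_T(2\pi t/T)$. The function
$$\zeta(t)=\partial_Tv_T(t)=(\partial_T\hat v_T)(2\pi t/T)-\frac tT\,v_T'(t)$$
solves the linearized equation. It is unbounded and has linear growth. By Proposition \ref{Simple}, the solutions of polynomial growth form a space of dimension at most $2$. So this space is spanned by $v_T'$ and $\zeta$, and (3) follows.
\end{proof}

From now on the parameters are again those in \eqref{geom}. In particular $\mu_1=\gamma$.

\begin{proof}[Proof of Theorem \ref{Singular}]
By Lemma \ref{Integral} and Proposition \ref{Radial}, $u=|x|^{-\gamma}v(\log|x|)$, where $v$ is a positive solution of \eqref{ODE} on $\re$. By Theorem \ref{Main}, we only have to exclude that $v\to0$ at infinity.

Suppose that this happens, and fix $\nu\in(\gamma/p,\gamma)$. The weights $\omega_N=\min(e^{\nu|t|},N)$ satisfy $\omega_N(t)\leq e^{\nu|t-s|}\omega_N(s)$. So $K$ is bounded in the norm $\sup\omega_N|\cdot|$, uniformly in $N$. Since $v=K(v^{p-1}v)$ and $v^{p-1}\to0$, we get
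$$\sup\omega_Nv\leq C+\tfrac12\sup\omega_Nv$$
with $C$ independent of $N$. Thus $v=O(e^{-\nu|t|})$, and then $v=Kv^p=O(e^{-\gamma|t|})$. This means that $u$ is bounded near the origin, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Count}]
Let $P_{g_T}v=cv^p$ with $v>0$. Integrating gives $\kappa\int v=c\int v^p$. So $c>0$, and after scaling we may assume that $c=\kappa$. Lift $v$ to the cylinder. Then $|x|^{-\gamma}v$ is unbounded near the origin. By Theorem \ref{Singular}, $v$ is either $1$ or a translate of $v_S$, where $S>T_0$ and $T/S$ is an integer $j$. Conversely, all these functions are solutions. This proves the first statement.

Now let $v=v_S$ with $S=T/j$, and let $V=pv^{p-1}$. By \eqref{modes}, it remains to study the operators $P_\ell-V$ on $T$-periodic functions.

\smallskip
\emph{The case $\ell\geq1$.} We show that $P_\ell-V$ is positive. Since $P_\ell\geq P_1$, it suffices to take $\ell=1$. Differentiate the equation for $|x|^{-\gamma}v(\log|x|)$ with respect to $x_1$, and use that $v$ is even. We find that the functions
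$$\chi_\pm=e^{\pm t}(\gamma v\pm v')$$
solve $P_1\chi=V\chi$. They are positive: $v$ is the image under $R_1$ of a positive function, and this implies $|v'|<\gamma v$.

The inverse $K_1$ of $P_1$ has a positive kernel which is $O(e^{-(\gamma+1)|t|})$. The characteristic roots of $P_1$ have modulus greater than $1$, so $\chi_\pm=K_1(V\chi_\pm)$. The function $h=\sqrt{\chi_+\chi_-}$ is periodic, and $\chi_+/\chi_-$ is not constant. The Cauchy--Schwarz inequality therefore gives $K_1(Vh)<h$. Hence $K_1V$ has spectral radius less than $1$ on periodic functions, and $P_1-V>0$.

\smallskip
\emph{The case $\ell=0$.} By Theorem \ref{Main}(3), the kernel of $P-V$ on $jS$-periodic functions is $\re v'$, for every $S>T_0$. So the number $\iota(j)$ of negative eigenvalues does not depend on $S$.

The $S$-periodic functions and their orthogonal complement are both invariant under $P-V$. As $S\to T_0$ the operator tends to $P-p$. On the complement, this limit operator is invertible and has $2j-2$ negative eigenvalues. Thus $\iota(j)=\iota(1)+2j-2$. Also $\iota(1)\geq1$, because $\int v(P-V)v<0$.

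Now minimize $\|w\|_{p+1}^{-2}\int wPw$ over $S$-periodic functions. If $w$ is a minimizer then, by duality, $|w|^{p-1}w$ maximizes the functional $I$ of Lemma \ref{Start}. Since the kernel of $K$ is positive, $w$ has one sign. So a multiple of $w$ is a positive solution of \eqref{ODE}. By minimality, its linearized operator has exactly one negative eigenvalue on $S$-periodic functions.

The constant solution has at least three negative eigenvalues, since $S>T_0$. So does $v_{S/i}$ for $i\geq2$, since $\iota(i)\geq3$. Therefore the minimizer is a multiple of a translate of $v_S$, and $\iota(1)=1$. We conclude that $\iota(j)=2j-1$.
\end{proof}

\section{Appendix}

We prove Lemma \ref{Power}. Let $u\in\CC$, with associated functions $F$ and $\Pi$ on $[a,b]$, and let $f=u^p$. It is clear that $f$ is a wave. We have
$$F_f(s^p)=ps^{p-1}F(s)+p(p-1)s^{p-2}\Pi(s).$$
Using $\Pi'=2F$, we find that $\Theta(s):=F_f'(s^p)$ is given by
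\begin{equation}\label{Theta}
\Theta=F'+3(p-1)\frac Fs+(p-1)(p-2)\frac\Pi{s^2},
\end{equation}
and that
\begin{equation}\label{E}
s\Theta'=sF''+(p-1)E,\qquad\text{where}\qquad E=3\Big(F'-\frac Fs\Big)+2(p-2)\Big(\frac Fs-\frac\Pi{s^2}\Big).
\end{equation}
We must show that $\Theta'<0$ at every point $s$ where $\Theta\leq0$. Fix such a point.

By \eqref{shape}, on $[a,s_*]$ we have
\begin{equation}\label{Pi}
F>0\qquad\text{and}\qquad 0\leq\Pi\leq2(s-a)F<2sF .
\end{equation}
Every point with $F'\geq0$ lies in $[a,s_*]$. At such a point, \eqref{Theta}, \eqref{Pi} and $p-2>-1$ give $\Theta\geq(p-1)(3F/s-\Pi/s^2)>0$. So our point satisfies $F'(s)<0$. It therefore lies in $[s_*,b]$, where $F''\leq0$. By \eqref{E} it is enough to show that $E(s)<0$.

Consider
$$A_1=sF'-F,\qquad A_2=s^2F'-2sF+\Pi .$$
Both are negative at $s_*$, by \eqref{Pi} and because $F'(s_*)\leq0$. On $[s_*,b]$ we have $A_1'=sF''\leq0$ and $A_2'=s^2F''\leq0$. So $A_1$ and $A_2$ are negative on all of $[s_*,b]$. We distinguish three cases.

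If $p\leq2$, then
$$E=(2p-1)\frac{A_1}s+(4-2p)\frac{A_2}{s^2}<0 .$$
If $p>2$ and $F(s)\leq0$, then $E\leq3A_1/s<0$. If $p>2$ and $F(s)>0$, then $\Theta(s)\leq0$ and \eqref{Theta} give $F'\leq-3(p-1)F/s$. Hence
$$E\leq\big(-9(p-1)-3+2(p-2)\big)\frac Fs=(2-7p)\frac Fs<0 .$$
This completes the proof. \qed

\end{document}
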